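\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{construction}{Construction}
\newtheorem{problem}{Open Problem}

\newcommand{\acc}{\mathsf{ACC}^0}
\newcommand{\tc}{\mathsf{TC}^0}
\newcommand{\maj}{\mathsf{MAJORITY}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Split}{\mathrm{Split}}

\title{Number-on-Forehead Protocols and Torus Approximations for All of TC\textsuperscript{0}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every function in \(\acc\) has an efficient number-on-forehead protocol with polylogarithmically many players.
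One way to see this is through torus polynomials: a polynomial of low degree is a sum of terms, each of which avoids some block of the input.
Lower bounds for such protocols are a classical approach to proving \(\maj \notin \acc\).

We show that protocols of this kind exist for all of \(\tc\), the class obtained by allowing \(\maj\) gates.
For every function in \(\tc\) and every partition of its \(n\) input bits into \(L\) blocks, we prove the following.
\begin{itemize}
\item If \(L \geq 2^{(\log\log n)^{c}}\), then the function has a public-coin simultaneous protocol in which each player sends one bit and the referee outputs the parity of these bits.
\item If \(L \geq 2^{(\log n)^{1-1/c}}\), then the function is approximated modulo one, on every input, by a sum of \(L\) functions that each avoid one block. This gives a deterministic simultaneous protocol of cost \(n^{o(1)}\).
\end{itemize}
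Here \(c\) depends only on the depth of the circuit.
Consequently, number-on-forehead lower bounds for slightly more than polylogarithmically many players imply lower bounds against threshold circuits of every constant depth.
\end{abstract}

\section{Introduction}

The class \(\acc\) consists of the functions computed by constant-depth, polynomial-size circuits with \(\mathsf{AND}\), \(\mathsf{NOT}\) and \(\mathsf{MOD}_m\) gates, for a fixed \(m\).
Allowing \(\maj\) gates gives \(\tc\).
Barrington's conjecture~\cite{Bar89} that \(\maj \notin \acc\) says that these two classes differ.

To prove the conjecture, one looks for a weakness of \(\acc\) that \(\tc\) does not share.
Bhrushundi, Hosseini, Lovett and Rao~\cite{BHLR19} proposed one: for every \(f \in \acc\), some real polynomial of polylogarithmic degree is close to \(f/2\) modulo one on all Boolean points.
Krishan and Vishwanathan~\cite{KV26} developed a duality method for lower bounds against these \emph{torus polynomials}.
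They view the method as a refinement of an older approach, which uses multiparty communication.
That older approach is the subject of this paper.

\begin{definition}[Number-on-forehead model~\cite{CFL83}]
Partition the \(n\) input bits into \(L\) blocks.
A function \emph{avoids} block \(j\) if it does not depend on the bits in that block.
In a \emph{simultaneous protocol}, player \(j\) sends a message that avoids block \(j\), and a referee computes the answer from the messages.
In a \emph{public-coin} protocol, the players also share a random string.
\end{definition}

A monomial of degree less than \(L\) avoids some block.
Hence a torus polynomial of degree less than \(L\) can be written as \(P_1 + \dots + P_L\), where \(P_j\) avoids block \(j\).
If player \(j\) sends the leading bits of the fractional part of \(P_j\), the referee learns \(f\).
So any function in \(\tc\) that is hard for every polylogarithmic number of players would prove Barrington's conjecture.
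We ask how hard the functions in \(\tc\) can be in this model.

\subsection{Previous Work}

H{\aa}stad and Goldmann~\cite{HG91} gave efficient protocols for depth-two circuits with a symmetric gate on top and small bottom fan-in.
By the theorem of Yao, Beigel and Tarui~\cite{Yao90,BT94}, these protocols cover \(\acc\).
They also led to lower bounds for restricted depth-three threshold circuits~\cite{HG91,RW93}.
Nisan~\cite{Nis93} and Viola~\cite{Vio15} gave protocols for polynomial threshold functions of low degree.

The lower bound method of Babai, Nisan and Szegedy~\cite{BNS92} stops at about \(\log n\) players.
Babai, G\'al, Kimmel and Lokam~\cite{BGKL04} proposed majorities of majorities, applied to wide blocks of columns, as candidates for passing this barrier.
A series of protocols for such composed functions~\cite{Gro94,BGKL04,ACFN15,CS14,Ham18} handles blocks of small width.
We know of no earlier result that gives nontrivial protocols for threshold circuits of arbitrary constant depth.

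For torus polynomials, Osaki and Mori~\cite{OM26} improved the degree bounds for \(\mathsf{AND}\) and for \(\acc\).
Wesonga~\cite{Wes26} proved lower bounds for \(\maj\) when the integer part of the polynomial is small.

\subsection{Our Results}

We allow circuits to use arbitrary symmetric gates.
The size \(s\) of a circuit is its number of wires, and we assume \(s \geq n\).
Our main result needs only quasi-polylogarithmically many players.

\begin{theorem}\label{thm:main}
For every \(h \geq 1\) there is a constant \(c\) such that the following holds for all large enough \(s\).
Let \(f\) have a circuit of symmetric gates of depth \(h\) and size \(s\).
Partition its input arbitrarily into
\[ L \geq 2^{c(\log\log s)^{h^2+h+1}} \]
blocks.
Then there is a distribution over Boolean functions \(F_1,\dots,F_L\), where \(F_j\) avoids block \(j\), such that for every input \(x\),
\[ \Pr\bigl[F_1(x) \oplus \dots \oplus F_L(x) \neq f(x)\bigr] \leq 2^{-\log^2 s}. \]
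\end{theorem}

The theorem applies, for instance, to majorities of majorities of any polynomial width.
It also applies to each output bit of division and iterated multiplication, which are in \(\tc\)~\cite{HAB02}.

With more players, we can remove the randomness.
The resulting statement is an approximation on the torus.

\begin{theorem}\label{thm:torus}
Fix \(h \geq 1\) and let \(s\) be large enough.
Let \(f\) be as above, and partition its input arbitrarily into
\[ L \geq 2^{(\log s)^{1-3^{-h-2}}} \]
blocks.
Then there are real functions \(P_1,\dots,P_L\), where \(P_j\) avoids block \(j\), such that \(\sum_j P_j(x) - f(x)/2\) is within \(1/s\) of an integer for every \(x\).
Hence \(f\) has a deterministic simultaneous protocol of cost \(s^{o(1)}\).
\end{theorem}

These theorems extend the connection of~\cite{HG91} from \(\acc\) to \(\tc\).

\begin{corollary}\label{cor:lb}
Let \(f_n\) be a family of functions whose inputs are partitioned into \(L(n)\) blocks.
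Either of the following conditions implies that the family is not in \(\tc\).
\begin{enumerate}
\item We have \(\log L(n) = (\log\log n)^{\omega(1)}\), and for infinitely many \(n\) there is an input distribution under which every parity of block-avoiding functions differs from \(f_n\) with probability at least \(1/n\).
\item For some \(\delta > 0\) we have \(L(n) \geq n^\delta\), and for infinitely many \(n\) every deterministic simultaneous protocol for \(f_n\) costs at least \(n^\delta\) bits.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first condition, apply Theorem~\ref{thm:main} and fix the random choice by averaging.
For the second, apply Theorem~\ref{thm:torus}.
\end{proof}

The same averaging limits the communication approach to Barrington's conjecture.
Under every input distribution, a function in \(\tc\) has correlation \(1-o(1)\) with a product of \(2^{(\log\log n)^{O(1)}}\) block-avoiding sign functions.
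So a separation of \(\tc\) from \(\acc\) by correlation bounds of the type in~\cite{BNS92} would have to work for every polylogarithmic number of players and yet fail for a quasi-polylogarithmic number.

Our results do not decide Barrington's conjecture.
They also give no bound on the torus \emph{degree} of \(\maj\), since a block-avoiding function may have large degree.

\subsubsection*{Our Method}

We rewrite the circuit as a sum of many circuits, each of which avoids some block.
Two operations are used.

The first is \emph{expansion}.
Suppose the sum entering a gate is divided into many parts.
Then the gate is, with high probability, a linear combination of gates that each read a small fraction of the parts.
This uses the sampling and interpolation idea of Alman and Williams~\cite{AW15}.
The new gates read several sums at once, and we must merge these into one sum without changing the characteristic.
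For this we adapt the valuation argument that Arsovski~\cite{Ars21} used for the \(p\)-adic Kakeya problem.

After expansion, each new gate touches few parts, but there are far too many gates for a union bound to find a place that all of them avoid.
The second operation, \emph{restriction}, replaces that union bound.
The layers above the new gates compute a polynomial of moderate degree \(\Delta\).
We multiply each gate by a univariate polynomial that vanishes at the places where the gate is bad, and then interpolate.
This is the conversion from replicated to Shamir secret sharing~\cite{Sha79,CDI05}.
It only requires each gate, separately, to be bad in less than a \(1/\Delta\) fraction of places.
The number of gates plays no role.
Witt polynomials show that every term of the interpolation is again a circuit of the same depth.

Restriction leaves each gate touching at most about \(\log\Delta\) places.
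We remove these by a recursive call on the layers above, which have smaller depth.

\subsubsection*{Organization}
Section~\ref{sec:prelim} defines the circuits we work with.
Sections~\ref{sec:expand} and~\ref{sec:restrict} develop the two operations.
We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and Theorem~\ref{thm:torus} in Section~\ref{sec:torus}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two, and \([m] = \{1,\dots,m\}\).
Constants in asymptotic notation may depend on the depth \(h\).
We often use the following fact, valid in any commutative ring for \(j \geq 0\):
\begin{equation}\label{eq:lift}
a \equiv b \pmod 2 \quad\Longrightarrow\quad a^{2^j} \equiv b^{2^j} \pmod{2^{j+1}}.
\end{equation}

\subsection{Layered Circuits}

\begin{definition}
A \emph{gate of length \(t\)} maps Boolean values \((y_\alpha)\) to \(\varphi(\sum_\alpha n_\alpha y_\alpha)\), where the \(n_\alpha\) are integers and \(\varphi : \Z \to \{0,1\}\) has period \(2^t\).
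We call \(\sum_\alpha n_\alpha y_\alpha\) the \emph{sum} of the gate.
The gate \emph{uses} \(y_\alpha\) if \(n_\alpha \neq 0\).

An \emph{\(i\)-layer circuit} has layers \(1,\dots,i\), numbered from the top.
The gates in layer \(\ell\) have a common length \(t_\ell\) and read from layer \(\ell+1\).
Layer \(i+1\) consists of Boolean variables.
An \emph{output} is the parity of a subset of layer \(1\), and accordingly we set \(t_0 = 1\).
\end{definition}

In particular, an output of a \(0\)-layer circuit is a parity of variables.
We always delete gates and variables that are not used by the layer above or by an output.

By inserting gates that copy a value, a circuit of symmetric gates of depth \(h\) and size \(s\) becomes an \(h\)-layer circuit.
It has at most \(2s\) gates per layer, all of length \(\lceil\log(s+1)\rceil\).

Two observations will be used throughout.
First, layers \(1,\dots,i-1\) of an \(i\)-layer circuit form an \((i-1)\)-layer circuit whose variables are the gates in layer \(i\).
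Second, a gate in layer \(i\) can be replaced by any integer combination of gates that is congruent to it modulo \(2^{t_{i-1}}\).

\section{Expanding a Gate}\label{sec:expand}

We first show that a function of several sums is a linear combination of gates, at a small cost in length.
Modulo an odd number, this would follow from Fourier inversion, as in~\cite{CP19}.
We need it modulo a power of two.
The proof follows the idea of~\cite{Ars21}; see~\cite{Dha21,LT24} for related results on hyperplane functions.

Call a positive integer \(\Lambda\) \emph{admissible} for \((m,t,u)\) if \(2^\Lambda > m(t+u\Lambda)\).

\begin{lemma}\label{lem:merge}
Let \(m,t,u \geq 1\), let \(\Lambda\) be admissible for \((m,t,u)\), and put \(t' = t+u\Lambda\).
Let \(F : \Z^m \to \Z\) have period \(2^t\) in each coordinate.
Then \(F\) is congruent modulo \(2^u\) to an integer combination of the \(2^{t'(m+1)}\) indicator functions
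\[ x \mapsto \bigl[\, c \cdot x \equiv a \!\!\pmod{2^{t'}} \,\bigr], \qquad 0 \leq c_1,\dots,c_m,a < 2^{t'}. \]
\end{lemma}

\begin{proof}
Start with \(u=1\).
By periodicity, we may take \(x\) nonnegative.
By Lucas's theorem, the functions \(\binom{x}{a}\) with \(a < 2^t\) form a basis of the \(\F_2\)-valued functions of period \(2^t\).
So it suffices to treat \(F = \prod_{i} \binom{x_i}{a_i}\) with all \(a_i < 2^t\).

Work in the field \(\F_2((z))\) of Laurent series, and put \(z_c = (1+z)^c - 1\).
Fix \(a < 2^t\), and for \(0 \leq c \leq a\) define
\[ \mu_{a,c} = \prod_{0 \leq c' \leq a,\ c' \neq c} (z_c - z_{c'})^{-1}. \]
The divided difference \(\sum_c \mu_{a,c} z_c^k\) is the complete homogeneous symmetric polynomial of degree \(k-a\) in \(z_0,\dots,z_a\).
It is \(0\) for \(k<a\), is \(1\) for \(k=a\), and is divisible by \(z\) for \(k>a\).
Since \((1+z)^{cx} = \sum_k \binom{x}{k} z_c^k\), we get
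\begin{equation}\label{eq:divdiff}
\sum_{c=0}^a \mu_{a,c} (1+z)^{cx} \in \binom{x}{a} + z\,\F_2[[z]].
\end{equation}
The order of vanishing of \(z_c - z_{c'}\) at \(z=0\) is the largest power of two dividing \(c-c'\).
Hence the pole of \(\mu_{a,c}\) has order at most \(2\sum_{v=0}^{t-1} 2^v \cdot 2^{t-1-v} = t2^t\).

Multiply~\eqref{eq:divdiff} over the \(m\) coordinates and take the constant term.
This writes \(F\), modulo \(2\), as a combination of functions \(\binom{c\cdot x}{k}\) with \(k \leq mt2^t < 2^{t+\Lambda}\).
Modulo \(2\), each of these depends only on \(c \cdot x \bmod 2^{t+\Lambda}\).
This proves the case \(u=1\).

For \(u>1\), let \(F_1\) be an integer combination of indicators modulo \(2^{t+\Lambda}\) with \(F_1 \equiv F \pmod 2\).
The function \((F-F_1)/2\) has period \(2^{t+\Lambda}\), and \(\Lambda\) is admissible for \((m,t+\Lambda,u-1)\).
Induction on \(u\) completes the proof.
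\end{proof}

Now we state the expansion operation.
The important feature is that the number of parts \(G\) is linear in the error parameter \(K\).

\begin{lemma}[Expansion]\label{lem:expand}
Let \(C,K,t,u \geq 1\) be integers and put \(G = 64C^3t^2(K+t)\).
Let \(\Lambda\) be admissible for \((G,t,u)\), and put \(t' = t+u\Lambda\).
Let \(g\) be a gate of length \(t\) whose sum is written as \(T_1+\dots+T_G\), where each \(T_a\) is an integer linear form.
Then there is a random integer combination \(\tilde g\) of at most \(2^{3Gt'}\) gates of length \(t'\) such that:
\begin{itemize}
\item each of these gates has a sum of the form \(\sum_{a \in A} c_a T_a\), for some \(A \subseteq [G]\) with \(|A| \leq G/C\);
\item on every assignment, \(\tilde g \equiv g \pmod{2^u}\) with probability at least \(1-2^{-K}\).
\end{itemize}
\end{lemma}

\begin{proof}
Put \(w = 8C^2t(K+t)\) and \(p = 4tw\), so that \(G = 2Cp\).
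For \(0 \leq j < t\), let \(v_{a,j}\) be bit \(j\) of \(T_a \bmod 2^t\), and let \(V_j = \sum_a v_{a,j}\).
Then \(g = \varphi(\sum_j 2^j V_j)\).

Sample \(p\) independent uniform indices from \([G]\).
Let \(\widehat V_j\) be \(G\) times the average of \(v_{a,j}\) over the sample, rounded down.
By Hoeffding's inequality, all the numbers \(V_j - \widehat V_j + w\) lie in \(\{0,\dots,2w+1\}\), except with probability
\[ 2t\exp(-2pw^2/G^2) = 2t\exp(-K-t) \leq 2^{-K}. \]
On this event, Newton interpolation expresses \(g\) as an integer combination of the products
\[ \prod_{j<t} \binom{V_j - \widehat V_j + w}{d_j}, \qquad 0 \leq d_j \leq 2w+1. \]
The coefficients depend only on the \(\widehat V_j\), and hence only on the sampled \(T_a\).
By Vandermonde's identity, the \(j\)th factor is an integer combination of monomials of degree at most \(d_j\) in the bits \(v_{a,j}\).
Again, the coefficients depend only on the sampled \(T_a\).

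So the interpolating expression has the form \(\sum_A F_A\), where \(F_A\) is an integer-valued function of \((T_a \bmod 2^t)_{a \in A}\) and
\[ |A| \leq p + t(2w+1) \leq 2p = G/C. \]
Apply Lemma~\ref{lem:merge} to each \(F_A\).
This produces at most \(2^G \cdot 2^{t'(G+1)} \leq 2^{3Gt'}\) gates.
\end{proof}

\section{Restricting a Circuit}\label{sec:restrict}

Our next goal is to evaluate a circuit over an extension of \(\F_2\), and to show that the result is still computed by a circuit of the same depth.
We use the classical Witt polynomials~\cite[Chapter II]{Ser79}, and include the short proof of the properties we need.

Fix \(e \geq 1\) and a monic integer polynomial of degree \(e\) that is irreducible modulo \(2\).
Let \(O\) be the quotient of \(\Z[\xi]\) by this polynomial.
Then \(O\) is a free abelian group with basis \(1,\xi,\dots,\xi^{e-1}\), and \(E = O/2O\) is the field with \(2^e\) elements.
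For \(x \in E\), let \(\tilde x \in O\) be its lift with coordinates in \(\{0,1\}\).

\begin{lemma}\label{lem:witt}
Let \(g\) be a gate of length \(t\) with sum \(\sum_\alpha n_\alpha y_\alpha\).
There is a polynomial \(p_g\) over \(\F_2\), of degree less than \(2^t\), that agrees with \(g\) on Boolean points and has the following property.
For any values \(x_\alpha \in E\), the value \(p_g(x)\) is determined by the \(t\) elements
\[ \sum_\alpha n_\alpha \tilde x_\alpha^{\,2^j} \bmod 2^t O, \qquad 0 \leq j < t. \]
\end{lemma}

\begin{proof}
Put \(w_j(x) = \sum_\alpha n_\alpha x_\alpha^{2^j}\), and define polynomials \(S_j\) recursively by
\begin{equation}\label{eq:witt}
\sum_{l \leq j} 2^l S_l^{\,2^{j-l}} = w_j.
\end{equation}
Then \(S_j\) has degree at most \(2^j\).
We check by induction that it has integer coefficients.
For \(l<j\) we have \(S_l(x)^2 \equiv S_l(x^2) \pmod 2\), where \(x^2\) denotes coordinatewise squaring.
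So~\eqref{eq:lift} gives
\[ \sum_{l<j} 2^l S_l(x)^{2^{j-l}} \equiv \sum_{l<j} 2^l S_l(x^2)^{2^{j-1-l}} = w_{j-1}(x^2) = w_j(x) \pmod{2^j}, \]
as required.

On a Boolean point, every \(w_j\) equals the sum \(T\) of the gate.
By~\eqref{eq:lift} and~\eqref{eq:witt}, we have \(T \equiv \sum_{l \leq j} 2^l (S_l \bmod 2) \pmod{2^{j+1}}\).
Thus \(S_0,\dots,S_{t-1}\), reduced modulo \(2\), are the bits of \(T \bmod 2^t\).
Let \(p_g\) be the multilinear polynomial in \(S_0,\dots,S_{t-1}\) that computes \(g\) from these bits.
Its degree is at most \(2^t-1\).

Finally, evaluate~\eqref{eq:witt} at \(\tilde x\).
By~\eqref{eq:lift}, the residues of \(S_0,\dots,S_{j-1}\) modulo \(2\) determine the terms with \(l<j\) modulo \(2^{j+1}\).
Together with \(w_j \bmod 2^{j+1}\), they therefore determine \(S_j \bmod 2\).
The property follows by induction on \(j\).
\end{proof}

We also need a family of samples such that each sparse set meets almost all of them rarely.
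This is a standard random construction.

\begin{lemma}\label{lem:design}
Let \(\lambda \geq 2\), and let \(H,L,D,N\) be positive integers with \(N \leq \lambda^D\).
There are maps \(Y_1,\dots,Y_N : [L] \to [H]\) with the following property.
For every \(B \subseteq [H]\) with \(|B| \leq H/(\lambda L)\), at most \(H\) indices \(\nu\) satisfy \(|Y_\nu^{-1}(B)| > D\).
\end{lemma}

\begin{proof}
Choose the maps independently and uniformly.
For fixed \(B\) and \(\nu\), the inequality holds with probability at most \(\binom{L}{D+1}(\lambda L)^{-D-1} \leq \lambda^{-D-1}\).
It holds for more than \(H\) indices with probability at most \((N\lambda^{-D-1})^{H+1} \leq 2^{-H-1}\).
There are at most \(2^H\) sets \(B\).
\end{proof}

We can now state the restriction operation.
It is exact, and it does not depend on the number of variables.
The reader interested only in Theorem~\ref{thm:main} may take \(a=u=1\).

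\begin{lemma}[Restriction]\label{lem:restrict}
Consider an \(i\)-layer circuit with outputs \(C_1,\dots,C_a\), and a function \(\Phi : \{0,1\}^a \to \Z/2^u\Z\).
Let \(\lambda \geq 2\), and suppose each variable \(\alpha\) comes with a set \(B_\alpha \subseteq [H]\) of size at most \(H/(\lambda L)\).
Put
\[ \Delta = 2^{t_1+\dots+t_i}, \qquad N = a2^{u-1}\Delta H + 1, \qquad e = \lceil \log(N+1) \rceil. \]
Suppose that \(\lambda^D \geq N\), and that \(\Lambda\) is admissible for \((t_\ell e, t_\ell, t_{\ell-1})\) for each \(\ell \in [i]\).

Then \(\Phi(C_1,\dots,C_a)\) is a sum of \(N\) terms, each of which is a \(\Z/2^u\Z\)-valued function of \(ae\) outputs of an \(i\)-layer circuit.
For each of these circuits:
\begin{enumerate}
\item there is a map \(Y : [L] \to [H]\) such that \(|Y^{-1}(B_\alpha)| \leq D\) for every variable \(\alpha\) that the circuit uses;
\item layer \(\ell\) has length \(t'_\ell = t_\ell + \Lambda t_{\ell-1}\), and has at most \(2^{t'_\ell(t_\ell e+1)}\) times as many gates as before.
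\end{enumerate}
If \(a=u=1\) and \(\Phi\) is the identity, then each term is a single output of its circuit.
\end{lemma}

\begin{proof}
Replace each gate \(g\) by the polynomial \(p_g\) from Lemma~\ref{lem:witt}.
The outputs become polynomials of degree at most \(\Delta\) over \(\F_2\).
Lift them to integer polynomials \(p_1,\dots,p_a\) of the same degrees.
View \(\Phi\) as a multilinear polynomial over \(\Z/2^u\Z\), and define
\[ P = \Phi\bigl(p_1^{2^{u-1}},\dots,p_a^{2^{u-1}}\bigr). \]
By~\eqref{eq:lift}, \(P\) agrees with \(\Phi(C_1,\dots,C_a)\) on Boolean points.
Its degree is at most \(a2^{u-1}\Delta\).

Work in the ring \(O/2^uO\), where every element with nonzero image in \(E\) is a unit.
Choose \(\beta_1,\dots,\beta_N\) in this ring with distinct nonzero images in \(E\).
Take \(Y_1,\dots,Y_N\) from Lemma~\ref{lem:design}, and define
\[ c_\alpha(z) = \prod_{\nu \,:\, |Y_\nu^{-1}(B_\alpha)| > D} (1 - z/\beta_\nu). \]
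This polynomial has degree at most \(H\), and \(c_\alpha(0)=1\).

For a Boolean assignment \(y\), put \(Q_y(z) = P\bigl((c_\alpha(z)y_\alpha)_\alpha\bigr)\).
It has degree less than \(N\), and \(Q_y(0) = P(y)\).
The differences of the \(\beta_\nu\) are units, so Lagrange interpolation gives constants \(\rho_\nu\), independent of \(y\), with \(Q_y(0) = \sum_\nu \rho_\nu Q_y(\beta_\nu)\).
Let \(\pi\) extract the coefficient of \(1\) in the basis \(1,\xi,\dots,\xi^{e-1}\).
Then
\begin{equation}\label{eq:terms}
P(y) = \sum_{\nu=1}^N \pi\bigl(\rho_\nu Q_y(\beta_\nu)\bigr).
\end{equation}

Fix \(\nu\).
It remains to compute the \(\nu\)th term by a circuit.
Assign the value \(x_\alpha = (c_\alpha(\beta_\nu) \bmod 2)\, y_\alpha \in E\) to each variable, and evaluate the polynomials \(p_g\) from the bottom up.
Each gate \(g\) receives a value \(x_g \in E\).
We build new layers, also from the bottom up, with the following property:
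\begin{quote}
For every old gate \(g\) in layer \(\ell\) and every \(\psi : E \to \Z\), the function \(y \mapsto \psi(x_g)\) is congruent modulo \(2^{t_{\ell-1}}\) to an integer combination of new gates in layer \(\ell\).
\end{quote}

By Lemma~\ref{lem:witt}, \(x_g\) is determined by \(t_\ell e\) integers modulo \(2^{t_\ell}\).
Each of these integers is a sum of functions \(\psi'(x_{g'})\), where \(g'\) ranges over layer \(\ell+1\) and \(\psi'(0)=0\).
For \(\ell<i\), the property for layer \(\ell+1\) makes such a sum congruent modulo \(2^{t_\ell}\) to an integer linear form in the new gates of that layer.
For \(\ell=i\), we use the identity
\[ \psi'(x_\alpha) = \psi'(c_\alpha(\beta_\nu) \bmod 2)\, y_\alpha. \]
This gives a linear form in the variables, and it omits every \(\alpha\) with \(|Y_\nu^{-1}(B_\alpha)|>D\).

In both cases, apply Lemma~\ref{lem:merge} to these \(t_\ell e\) linear forms, with \(t_{\ell-1}\) in the role of \(u\).
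It supplies \(2^{t'_\ell(t_\ell e+1)}\) gates of length \(t'_\ell\), and the same gates work for every \(\psi\).
This establishes the property, along with items 1 and 2.

By~\eqref{eq:lift}, the \(\nu\)th term of~\eqref{eq:terms} depends only on the \(a\) values \(p_j(x) \in E\).
Each of these is a sum of values \(x_g\) from layer \(1\).
So each of its \(e\) coordinates is an output of the new circuit.
When \(i=0\), the same follows directly from the identity above.
Finally, if \(a=u=1\) and \(\Phi\) is the identity, the term is \(\pi(\rho_\nu p_1(x))\).
This is \(\F_2\)-linear in \(p_1(x)\), so it is itself an output.
\end{proof}

\section{Protocols for \textsf{TC}\textsuperscript{0}}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}.
All circuits here have one output, and sums of circuits are taken modulo \(2\).

\subsection{Parameters}

Put \(\tau = \lceil\log s\rceil^2\), which will bound the length of every gate.
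Let \(D\) be the least power of two with \(D \geq (h+1)\tau\), and put
\[ r = \log D + 1, \qquad R = (3r)^h, \qquad \kappa = 3DR+\tau. \]
Starting from \(L_0 = D+1\), define for \(i \in [h]\)
\[ \Gamma_i = (L_{i-1}D)^4, \qquad H_i = \Gamma_i^{R+1}, \qquad L_i = H_i^{\,r}. \]
Since \(r = O(\log\log s)\) and \(\log L_i \leq 8r(R+1)\log L_{i-1}\), we have
\begin{equation}\label{eq:players}
\log L_h = O\bigl((\log\log s)^{h^2+h+1}\bigr).
\end{equation}
Finally, put \(\Lambda = 2\lceil\log L_h\rceil\).
For large \(s\), it is admissible for every \((m,t,u)\) with \(m \leq L_h\) and \(t,u \leq \tau\).

\subsection{Splitting a Circuit}

We define a recursive procedure that rewrites a circuit as a sum of labelled circuits.
It applies expansion and restriction to the circuits in a growing list.
The \emph{age} of a circuit is the number of expansion and restriction steps in its history, counted from the start of the outermost call and including the steps inside recursive calls.

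\begin{construction}[\(\Split_i\)]\label{cons:split}
\mbox{}

\noindent\textbf{Input}: An \(i\)-layer circuit in which each variable \(\alpha\) has a set \(B_\alpha \subseteq [L_i]\) of at most \(D\) \emph{blocked} labels.

\noindent\textbf{Output}: A list of \(i\)-layer circuits with labels in \([L_i]\). A circuit with label \(b\) uses no variable for which \(b\) is blocked.

\smallskip
If \(i=0\), the circuit is a parity of variables.
Assign each variable to one of the \(D+1\) labels that is not blocked for it, and return the resulting \(D+1\) parities.

If \(i \geq 1\), identify \([L_i]\) with the leaves of an \(H_i\)-ary tree of depth \(r\).
Place the input circuit at the root.
We maintain the following invariant: if a circuit is at a node \(v\) of depth \(d\), then each variable it uses has at most \(D/2^d\) blocked leaves below \(v\).

Call a child of \(v\) \emph{heavy} for a variable if more than \(D/2^{d+1}\) of that variable's blocked leaves lie below the child.
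By the invariant, each variable has at most one heavy child.
Process a circuit at an internal node \(v\) as follows.

\begin{enumerate}
\item \emph{Expand layer \(i\).}
Let \(j\) be the age of the circuit, and put \(k = \Gamma_i^{j+1}\).
Take \(G\) from Lemma~\ref{lem:expand} with \(C = 4L_{i-1}\), \(K = k+\kappa\), \(t=t_i\) and \(u=t_{i-1}\).
Divide the children of \(v\) into \(G\) parts, each of size at most \(2H_i/G\).

Write the sum of each gate in layer \(i\) as \(T_1+\dots+T_G\), where \(T_a\) contains the variables whose heavy child lies in part \(a\).
Variables without a heavy child go into \(T_1\).
Replace each gate by its expansion.

Each new gate \(g\) reads the forms \(T_a\) from at most \(G/C\) parts.
Let \(A_g\) be the union of these parts.
Then \(|A_g| \leq H_i/(2L_{i-1})\), and no child outside \(A_g\) is heavy for any variable used by \(g\).

\item \emph{Restrict the layers above.}
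Regard the new gates \(g\) as the variables of an \((i-1)\)-layer circuit.
Apply Lemma~\ref{lem:restrict} with the sets \(A_g\), and with \(a=u=1\), \(\lambda=2\), \(H=H_i\) and \(L=L_{i-1}\).
Each resulting circuit comes with a map \(Y\) from \([L_{i-1}]\) to the children of \(v\).
It uses only gates \(g\) with \(|Y^{-1}(A_g)| \leq D\).

\item \emph{Recurse.}
Call \(\Split_{i-1}\) on each of these circuits, with \(Y^{-1}(A_g)\) as the blocked set of \(g\).
A returned circuit with label \(b\) uses only gates \(g\) with \(Y(b) \notin A_g\).
Put these gates back as layer \(i\), and place the circuit at the child \(Y(b)\).
This child is not heavy for any variable in use, so the invariant holds.
\end{enumerate}

When all circuits have reached leaves, return them, labelled by their leaves.
Since \(D/2^r<1\), the invariant gives the required property of the labels.
\end{construction}

We must check that the two lemmas apply at every step.
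The key point is that the growth factor \(\Gamma_i\) of layer \(i\) depends only on the parameters of the layers above it.
Thus the requirements on the parameters are not circular.

\begin{claim}\label{clm:bounds}
Let \(s\) be large enough.
Run \(\Split_h\) on a circuit with at most \(2s\) gates per layer, all of length \(t_* = \lceil\log(s+1)\rceil\).
Then every step is well defined, and every circuit that arises has age at most \(R\).
A circuit of age \(j\) has all lengths at most \(\tau\), and has at most \(2^{\Gamma_i^{j+1}}\) gates in layer \(i\).
\end{claim}

\begin{proof}
A call to \(\Split_i\) increases the age by at most \(R_i\), where \(R_0=0\) and \(R_i = r(2+R_{i-1})\).
So ages are at most \(R_h \leq R\).
We prove the remaining statements together, by induction on the age.

\emph{Lengths.}
Each step increases \(t_i\) by at most \(\Lambda t_{i-1}\), and \(t_0=1\).
Hence \(t_i \leq t_*(1+R\Lambda)^i\) throughout.
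Both \(R\) and \(\Lambda\) are \((\log\log s)^{O(1)}\), so this is at most \(\tau\).

\emph{Expansion.}
Layer \(i\) has at most \(2^k\) gates, and \(k \geq D^4 \geq \kappa+\tau\).
Therefore \(G \leq 2^{13}L_{i-1}^3\tau^2 k\).
The logarithm of the new number of gates is at most
\[ k + 3G\tau \leq 4G\tau \leq 2^{15}L_{i-1}^3\tau^3 k \leq \Gamma_i k. \]
The age before the step is at most \(R-1\), so also \(G \leq \Gamma_i^{R+1} = H_i \leq L_h\).
Thus the children can be divided as stated, and \(\Lambda\) is admissible.

\emph{Restriction.}
We have \(\Delta \leq 2^{(h-1)\tau}\), and \(H_i < 2^\tau\) by~\eqref{eq:players}.
Hence \(N \leq 2^D\) and \(e \leq D+1\).
Also \(t_\ell e \leq D^4 \leq L_h\), so \(\Lambda\) is admissible.
The logarithm of the number of gates in layer \(\ell\) grows by at most \(\tau(\tau e+1) \leq D^4\).
This is within the allowed factor \(\Gamma_\ell\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
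By~\eqref{eq:players}, we can choose \(c\) so that \(L \geq L_h\).
Write the circuit for \(f\) as an \(h\)-layer circuit.
Block the label \(j \in [L_h]\) for exactly the input bits in block \(j\), and run \(\Split_h\).
Let \(F_j\) be the sum of the returned circuits with label \(j\), and let \(F_j=0\) for \(j>L_h\).
Then \(F_j\) avoids block \(j\).

Fix an input \(x\).
All steps other than expansion preserve the sum of the circuits exactly.
Each expansion step uses fresh randomness, and the values entering the expanded layer are determined by \(x\) and the earlier choices.
By a union bound over the at most \(2^k\) gates in that layer, the step changes the value at \(x\) with probability at most \(2^k 2^{-K} = 2^{-\kappa}\).

A restriction step creates at most \(2^D\) circuits, and a call to \(\Split_0\) creates \(D+1\).
Each of these occurs at most \(R\) times in the history of any circuit.
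So the total number of expansion steps is at most \(R\bigl(2^D(D+1)\bigr)^R \leq 2^{3DR}\).
The probability that \(\bigoplus_j F_j(x) \neq f(x)\) is therefore at most \(2^{3DR-\kappa} = 2^{-\tau}\).
\end{proof}

\section{Approximation on the Torus}\label{sec:torus}

We now prove Theorem~\ref{thm:torus}.
Working modulo one lets us replace a random choice by an average, as in~\cite[Lemma 14]{BHLR19}.
Averaging increases the precision we need, and we can afford it only a constant number of times.
We therefore remove one whole layer at a time, at the price of more players.

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
We choose new parameters:
\[ \tau = \bigl\lceil (\log s)(\log\log s)^{h+1} \bigr\rceil, \quad \gamma_i = 1-3^{-i-1}, \quad L_i = \bigl\lceil 2^{\tau^{\gamma_i}} \bigr\rceil, \quad D_i = \bigl\lceil c\,\tau^{1-\gamma_i} \bigr\rceil. \]
Here \(0 \leq i \leq h\), and \(c\) is a large constant.
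For large \(s\), the hypothesis gives \(L \geq L_h\).

An \emph{\(i\)-term} is a real function \(\Phi(C_1,\dots,C_a)\) of outputs of an \(i\)-layer circuit, whose variables are Boolean functions of the input \(x\).
It comes with a list of \(L_i\) blocks, with repetitions allowed.
Each variable has at most \(D_i\) blocked positions in this list, and avoids the blocks at all other positions.

We show, for \(i=h,\dots,0\), that \(f/2\) is approximated modulo one by a sum of \(2^{O(\tau)}\) \(i\)-terms.
Each term will have \(a = \tau^{O(1)}\), lengths at most \(\tau\), and at most \(2^{\tau^4}\) gates per layer.
For \(i=h\), the function \(f/2\) is itself such a term.

Suppose we have \(W\) \(i\)-terms, where \(i \geq 1\).
Put \(\eta = 1/((2h+1)sW) = 2^{-O(\tau)}\).
We process each term in three steps.

\smallskip\noindent\emph{Expanding the bottom layer.}
Attach a set \(A\) of positions to each gate in layer \(i\), initially empty.
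We perform \(D_i\) rounds of expansion.
After \(d\) rounds, every variable used by a gate will have at most \(D_i-d\) blocked positions outside the set \(A\) of that gate.

In each round, use Lemma~\ref{lem:expand} with \(C = 2D_iL_{i-1}^2\), \(u=t_{i-1}\) and \(\Lambda=\tau\).
If the layer currently has at most \(2^k\) gates, take \(K = k+\lceil\log(2D_i/\eta)\rceil\).
Divide the positions into \(G\) parts of size at most \(2L_i/G\).
For a gate with set \(A\), put each variable into the form \(T_a\) for which part \(a\) contains its first blocked position outside \(A\).
If it has no such position, put it into \(T_1\).
The set attached to a new gate is \(A\) together with the parts that the new gate reads.
This maintains the stated property.

Since \(D_i \leq \tau\), the lengths in layer \(i\) stay below \(2\tau^3\).
So each round multiplies \(k\) by at most \((C\tau)^{O(1)}\), and in every round
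\[ \log G = O(D_i \log L_{i-1}) = O\bigl(\tau^{1-2\cdot 3^{-i-1}}\bigr) = o(\tau^{\gamma_i}). \]
Thus \(G \leq L_i\), and \(\Lambda=\tau\) is admissible.

At the end, each gate in layer \(i\) avoids the blocks at all positions outside its set \(A\), and
\[ |A| \leq 2D_iL_i/C = L_i/L_{i-1}^2. \]
From now on we regard these gates as the variables of an \((i-1)\)-layer circuit.
On each input, all outputs of this circuit are correct with probability at least \(1-\eta/2\).

\smallskip\noindent\emph{Averaging.}
Reduce \(\Phi\) modulo one, so that its values lie in \([0,1)\).
Take \(M = O(n/\eta^2)\) independent copies of the expanded circuit.
By Hoeffding's inequality and a union bound over the \(2^n\) inputs, we can fix the copies so that at most \(\eta M\) of them err on any input.
The sum of \(\Phi/M\) over the copies is then within \(\eta\) of the term.

Round the values of \(\Phi/M\) to multiples of \(2^{-u}\), where now \(u = \lceil\log(M/\eta)\rceil = O(\tau)\).
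This adds an error of at most \(\eta\).
Modulo one, each copy is now \(2^{-u}\) times a \(\Z/2^u\Z\)-valued function of its outputs.

\smallskip\noindent\emph{Restricting.}
Apply Lemma~\ref{lem:restrict} to each copy, with \(H=L_i\), and with \(L_{i-1}\) in the roles of both \(\lambda\) and \(L\).
Here \(N = 2^{O(\tau)}\), with a constant independent of \(c\).
So \(\lambda^{D_{i-1}} \geq N\) if \(c\) is large enough.
Each map \(Y\) selects a list of \(L_{i-1}\) blocks, and we obtain \((i-1)\)-terms.

We have \(e=O(\tau)\), so we can use \(\Lambda = O(\log\log s)\) in this step.
It multiplies the largest length by \(O(\log\log s)\), the number of outputs by \(O(\tau)\), and the number of gates per layer by \(2^{O(\tau^3)}\).
The number of terms grows by the factor \(MN = 2^{O(\tau)}\).
Since there are only \(h\) such stages, all the stated bounds hold.
Each stage adds an error of at most \(2\eta W = 2/((2h+1)s)\).

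\smallskip
It remains to handle the \(0\)-terms.
Round their values to multiples of \(2^{-u}\), for some \(u=O(\tau)\), with total error at most \(1/((2h+1)s)\).
A parity of variables equals \(\frac12\bigl(1-\prod_\alpha(1-2y_\alpha)\bigr)\).
Modulo \(2^u\), this is an integer polynomial of degree at most \(u\).
So, modulo one, each \(0\)-term is a polynomial of degree at most \(au\) in its variables.
A monomial of this polynomial has at most \(auD_0 < L_0\) blocked positions, and hence avoids one of the first \(L_h\) blocks.
Collecting the monomials according to the block they avoid gives \(P_1,\dots,P_L\), with total error at most \(1/s\).

For the protocol, each player \(j \leq L_h\) sends \(P_j \bmod 1\) to within \(1/(16L_h)\).
The referee learns \(f/2\) modulo one with error less than \(1/4\), which determines \(f\).
The cost is \(O(L_h\log L_h) = s^{o(1)}\).
\end{proof}

\subsection{Proposed Directions}

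A gap remains between our protocols and those for \(\acc\), both in the number of players and in the use of randomness.

\begin{problem}
Does every function in \(\tc\) have a deterministic simultaneous protocol with polylogarithmically many players and polylogarithmic cost?
\end{problem}

A negative answer would prove Barrington's conjecture.
A positive answer would rule out this communication approach to it completely.

The restriction lemma uses little about the upper layers beyond their degree as a polynomial, whereas the expansion lemma depends on the gates being symmetric.
This suggests looking next at \(\mathsf{NC}^1\).
By Corollary~\ref{cor:lb}, a negative answer to the following question would separate \(\mathsf{NC}^1\) from \(\tc\).

\begin{problem}
Does the word problem over \(S_5\) have protocols like those of Theorem~\ref{thm:main}, under every partition of its input?
\end{problem}

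\end{document}
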